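\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\bC{\mathbb C}\def\bP{\mathbb P}
\def\ts{\otimes}\def\Th{\Theta}\def\vt{\vartheta}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The rank five theta map]{Base locus and degree of the rank five theta map of a genus two curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

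\begin{abstract}
In this paper we determine the base locus and the degree of the theta map for rank 5 vector bundles on an arbitrary curve of genus two. They were known up to rank 4, the last case being due to Pauly. The degree equals 9224 unless the Jacobian has real multiplication of discriminant 5. In that case there are additional base points, and we compute the resulting drop of the degree. We also prove that the degree depends on the curve in every rank at least 5.
\end{abstract}

\maketitle

\section{Introduction}
We consider two problems about vector bundles on a smooth projective complex curve $C$ of genus two. The first one is enumerative. Let $\cM_r$ be the moduli space of semistable bundles of rank $r$ and degree $r$ with a fixed determinant, and let $(J,\Th)$ be the Jacobian of $C$. The theta map
\[\theta_r:\cM_r\dashrightarrow|r\Th|,\qquad E\mapsto\{a\in J\mid H^0(C,E\ts a)\ne0\},\]
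is a rational map between varieties of the same dimension $r^2-1$, and one would like to know its degree. Beauville \cite{beauville} proved that $\theta_r$ is generically finite of degree at least $2^{\lfloor r/3\rfloor}$, and Brivio and Verra \cite{brivio} related its general fibre to Brill-Noether loci of curves in $J$. The degree is $1$ for $r=2$ by Narasimhan and Ramanan \cite{nr}, it is $2$ for $r=3$ (see Ortega \cite{ortega}), and it is $30$ for $r=4$ by Pauly \cite{pauly}. To our knowledge no other value has been computed. We will find the degree for $r=5$ and for every curve.

The second problem is to describe the base locus $B_r$ of $\theta_r$, that is, the set of bundles $E$ with $H^0(E\ts a)\ne0$ for all $a\in J$ (see the survey \cite[\S6]{popa}). Raynaud \cite{raynaud} proved that $B_r$ is empty for $r\le3$ and constructed base points of rank $4$ from the Fourier-Mukai transform of $\cO_J(2\Th)$. Pauly \cite{pauly}, following work of Hitching \cite{hitching} on symplectic bundles, showed that $B_4$ consists of $16$ Raynaud bundles and is reduced. We will give a complete description of $B_5$.

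To state the results, note that the construction of Raynaud makes sense for any ample line bundle $H$ on $J$. It produces a stable bundle $R_H$ on $C$ of rank $\frac12H^2$ and degree $H\cdot\Th$. Put
\[\Sigma_r(C)=\{H\in\NS(J)\mid H^2=2r,\ H\cdot\Th=r\},\qquad \nu_r(C)=|\Sigma_r(C)|.\]
For example, $\Sigma_4(C)=\{2\Th\}$. The number $\nu_5(C)$ counts the symmetric endomorphisms $\varepsilon$ of $(J,\Th)$ with $\varepsilon^2=\varepsilon+1$, so it is zero outside of the Humbert surface of discriminant $5$. The base locus in rank five is as follows (see Theorem \ref{th:base}).

\begin{theorem}
The locus $B_5$ is the disjoint union of an abelian surface $Z\simeq J/J[2]$ and of $25\nu_5(C)$ reduced points. The points of $Z$ are direct sums of a rank $4$ Raynaud bundle and a line bundle. The isolated points are the bundles $R_H$ in $\cM_5$ with $H\in\Sigma_5(C)$.
\end{theorem}

In particular, on a general curve every stable bundle in $\cM_5$ has a theta divisor, although this is false in rank $4$. We will show that a single blow-up resolves $\theta_5$. This leads to our main formula (see Theorem \ref{th:degree}).

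\begin{theorem}
For any curve $C$ of genus two, we have
\[\deg\theta_5=9224-25\,\nu_5(C).\]
\end{theorem}

For $r\le4$ the degree is the same for all curves. The next result (see Theorem \ref{th:drop}) shows that this never happens in higher rank.

\begin{theorem}
Let $r\ge5$ and let $d_r$ be the degree of $\theta_r$ for a general curve. Then
\[\deg\theta_r\le d_r-r^2\nu_r(C)\]
for any curve $C$, and there exist curves with $\nu_r(C)>0$.
\end{theorem}

We do not compute $d_r$ for $r\ge6$, and this problem remains open.

The proofs take place mostly on the Jacobian. Base points were characterized by Hein \cite{hein} as the bundles receiving a nonzero map from a Raynaud bundle $R_{n\Th}$ with $n$ large. Our observation is that, for a stable base point $E$ of rank $r$, either $E$ or its Serre dual receives a nonzero map from some $R_H$ with $H\cdot\Th\le r$. For $r\le5$ the Hodge index theorem forces this map to be an isomorphism. The new difficulty in the computation of the degree is that the surface $Z$ lies in the singular locus of $\cM_5$. The transversal singularity is the cone over $\bP^3\times\bP^3$, the local model of a wall-crossing for a $\bC^*$-quotient as in \cite{thaddeus}. We show that the leading term of the theta function does not vanish on the projectivized normal cone of $Z$. The contribution of $Z$ to the degree can then be expressed through the Chern classes of the two bundles of extensions between the summands.

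\section{Preliminaries}
Let $K$ be the canonical bundle of $C$ and let $\kappa$ be a theta characteristic. We identify the points of $J=\Pic^0(C)$ with line bundles and put $\Th=\{a\in J\mid h^0(\kappa\ts a)>0\}$. The numerical class of a line bundle on $J$ is denoted by the same letter, so that $\Th^2=2$. For a coherent sheaf $\cA$ on $J$ we write $\deg\cA=c_1(\cA)\cdot\Th$. The symbols $\End E$ and $\End_0E$ stand for the sheaves of all and of traceless endomorphisms.

\subsection{Chern characters}
Let $\cP$ be the Poincar\'e bundle on $C\times J$, normalized at a point of $C$, and let $p:C\times J\to J$ and $p_C:C\times J\to C$ be the projections. By the Grothendieck-Riemann-Roch theorem, for any bundle $F$ on $C$ and any integer $n$,
\begin{equation}\label{eq:grr}
\ch Rp_*(F\ts\cP^n)=\chi(F)-n^2\rk(F)\,\Th.
\end{equation}
In the same way, for any line bundle $H$ on $J$, the complex $Rp_{C*}(H\ts\cP)$ has rank $\frac12H^2$ and degree $-H\cdot\Th$.

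\subsection{Theta map}\label{sec:theta}
We take $\kappa^r$ as the fixed determinant in the definition of $\cM_r$. The inverse of the determinant of cohomology defines the ample generator $\cL$ of $\Pic\cM_r$ \cite{dn}. On $\cM_r\times J$ it defines the line bundle $\cL\boxtimes\cO(r\Th)$ together with a section
\[\vt\in H^0(\cM_r,\cL)\ts H^0(J,\cO(r\Th))\]
vanishing at $(E,a)$ if and only if $h^0(E\ts a)>0$. This section induces $\theta_r$, which is the map given by the complete linear system $|\cL|$ \cite{bnr}. The same construction applies to any other determinant of degree $r$, with $\cO(r\Th)$ replaced by a translate. The section $\vt$ is multiplicative on direct sums.

We will need the standard local description of $\vt$. Consider a deformation of a bundle $E$ over a smooth germ and fix $a\in J$. Up to a unit, $\vt(-,a)$ is the determinant of a square matrix of size $h^0(E\ts a)$ which vanishes at the origin. The derivative of this matrix along a tangent vector with Kodaira-Spencer class $\xi\in H^1(\End E)$ is the cup product
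\begin{equation}\label{eq:cup}
\xi\cup-:H^0(E\ts a)\to H^1(E\ts a).
\end{equation}

\subsection{Semihomogeneous bundles}\label{sec:semihom}
Let $A$ be the dual abelian surface of $J$. The map $x\mapsto\cP_x=\cP|_{x\times J}$ embeds $C$ into $A$, with $C^2=2$ and $\cO_A(C)|_C=K$. The Poincar\'e bundle on $A\times J$ restricts to $\cP$, and restriction to $C$ identifies $\Pic^0(A)$ with $J$. A bundle $W$ on $A$ is said to satisfy $\mathrm{IT}_0$ if $H^i(W\ts a)=0$ for all $i>0$ and $a\in J$. This holds if the pull-back of $W$ by an isogeny is a direct sum of ample line bundles.

Let $H$ be an ample line bundle on $J$ and let $h=\frac12H^2$. The kernel $K(H)$ of the isogeny $\phi_H:J\to A$ has order $h^2$. Let $W_H$ be the dual of the Fourier-Mukai transform of $H$. It is a bundle of rank $h$ on $A$ with the following properties, due to Mukai \cite{mukai_semi,mukai_duality}:
\begin{enumerate}
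\item $\phi_H^*W_H\simeq H^{\oplus h}$. In particular, $c_1(W_H)^2=2h$.
\item $\End W_H\simeq\bigoplus_{\eta\in K(H)}\eta$.
\item $W_H$ satisfies $\mathrm{IT}_0$, and its transform is a line bundle of class $-H$.
\item When $H$ runs through its numerical class, $W_H$ runs through the twists of one bundle by the elements of $J$.
\end{enumerate}

\begin{theorem}[{\cite[Theorem 2.5]{pp}}]\label{th:pp}
If the bundles $W,W'$ on $A$ satisfy $\mathrm{IT}_0$, then the multiplication map
\[\bigoplus_{a\in J}H^0(W\ts a)\ts H^0(W'\ts a^{-1})\to H^0(W\ts W')\]
is surjective.
\end{theorem}

\subsection{Segre classes}
Let $X$ be a projective variety of dimension $n$ with a line bundle $\cL$. Let $\pi:\widetilde X\to X$ be the blow-up of a closed subscheme $Y\ne X$ and let $D$ be the exceptional divisor. Then (see \cite[\S4.4]{fulton})
\begin{equation}\label{eq:segre}
(\pi^*\cL-D)^n=\cL^n-\int_Y(1+c_1(\cL))^n\cap s(Y,X),
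\end{equation}
where $s(Y,X)$ is the Segre class of the normal cone. We follow the conventions of \cite{fulton}. Thus $\bP(\cN)$ is the bundle of lines in a vector bundle $\cN$, and $s(\cN)=c(\cN)^{-1}$.

\section{Raynaud bundles}
\subsection{Bundles attached to polarizations}

\begin{definition}
For an ample line bundle $H$ on $J$, let
\[R_H=W_H|_C=\big(p_{C*}(H\ts\cP)\big)^*.\]
It has rank $\frac12H^2$ and degree $H\cdot\Th$. If $H$ has class $2\Th$, we call $R_H$ a rank $4$ Raynaud bundle.
\end{definition}

\begin{lemma}\label{lm:stable}
The bundle $R_H$ is stable, and $R_H\ts a\simeq R_H$ if and only if $a\in K(H)$.
\end{lemma}
\begin{proof}
On the \'etale Galois cover $\phi_H^{-1}(C)\to C$ the bundle $R_H$ becomes a direct sum of copies of one line bundle. Therefore it is polystable. The space
\[\Hom(R_H,R_H\ts a)=\bigoplus_{\eta\in K(H)}H^0(C,\eta\ts a)\]
has dimension one for $a\in K(H)$ and is zero otherwise. Both statements follow.
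\end{proof}

\begin{remark}\label{rk:sigma}
Any class $H\in\Sigma_r(C)$ is ample. The class $2H-r\Th$ is orthogonal to $\Th$ and has square $-2r(r-4)$. By the Hodge index theorem the set $\Sigma_r(C)$ is finite, it is empty for $r\le3$, and $\Sigma_4(C)=\{2\Th\}$. The principal polarization identifies $\NS(J)$ with the group of symmetric endomorphisms of $J$. Under this identification $H\cdot\Th$ and $\frac12H^2$ are the trace and the determinant on the tangent space \cite[\S5.2]{bl}. For $r\ge5$ the number $r(r-4)$ is not a square, so $\Sigma_r(C)$ is the set of symmetric endomorphisms $x$ with $x^2-rx+r=0$. For $r=5$ this means that $\varepsilon=x-2$ satisfies $\varepsilon^2=\varepsilon+1$.
\end{remark}

\begin{lemma}\label{lm:h0}
Let $H\in\Sigma_r(C)$. Then
\begin{enumerate}
\item The bundle $W_H^*(C)$ satisfies $\mathrm{IT}_0$.
\item We have $h^0(R_H\ts a)=1$ for all $a\in J$, and $p_*(R_H\ts\cP)$ is a line bundle of class $-H$.
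\end{enumerate}
\end{lemma}
\begin{proof}
1. The bundle $\phi_H^*(W_H^*(C))$ is a direct sum of line bundles of class $\phi_H^*\delta$, where $\delta=C-\frac1rc_1(W_H)$. We have $c_1(W_H)\cdot C=\deg R_H=r$ and $c_1(W_H)^2=2r$. Hence $\delta\cdot C=1$ and $\delta^2=\frac2r$, so $\delta$ is ample.

2. By the first part and Serre duality, $W_H(-C)\ts a$ has cohomology only in degree~$2$. Therefore the restriction $H^0(W_H\ts a)\to H^0(R_H\ts a)$ is an isomorphism for all $a$, and we can apply property (3) from Section \ref{sec:semihom}.
\end{proof}

\begin{corollary}\label{cr:count}
The space $\cM_r$ contains exactly $r^2\nu_r(C)$ bundles of the form $R_H$. All of them belong to $B_r$.
\end{corollary}
\begin{proof}
By Lemma \ref{lm:h0} these bundles are base points, and $R_H$ determines the class $H\in\Sigma_r(C)$. For a given $H$ there are $r^4$ elements $a\in J$ with $\det(R_H\ts a)=\kappa^r$. Two of them give isomorphic bundles if and only if they differ by an element of the group $K(H)$, which has order $r^2$.
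\end{proof}

\subsection{Transversality}
For $r=4$ the following result is due to Pauly \cite{pauly}, who proved it using Pfaffian divisors.

\begin{proposition}\label{pr:reduced}
Let $H\in\Sigma_r(C)$ and $R=R_H$. Then the derivative of $\vt$ at $R$ is injective on $H^1(\End_0R)$. In particular, the points of Corollary \ref{cr:count} are isolated reduced points of the base scheme.
\end{proposition}
\begin{proof}
Let $\xi\in H^1(\End_0R)$ be in the kernel. As $h^0(R\ts a)=1$, the cup product \eqref{eq:cup} vanishes for every $a\in J$. By Serre duality, $\xi$ annihilates the images of all the maps
\[H^0(R\ts a)\ts H^0(R^*\ts K\ts a^{-1})\to H^0(\End R\ts K).\]
We apply Theorem \ref{th:pp} to $W_H$ and $W_H^*(C)$, whose restrictions to $C$ are $R$ and $R^*\ts K$. It implies that $\xi$ annihilates the image of the restriction map
\[H^0(A,\End W_H\ts\cO(C))=\bigoplus_{\eta\in K(H)}H^0(A,\eta(C))\to\bigoplus_{\eta\in K(H)}H^0(C,\eta\ts K).\]
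This map is surjective on the summands with nontrivial $\eta$, because $H^1(A,\eta)=0$. These summands add up to $H^0(\End_0R\ts K)=H^1(\End_0R)^*$. Hence $\xi=0$.
\end{proof}

\section{Base locus}

\begin{proposition}\label{pr:stable base}
Let $E$ be a stable bundle of rank $r\le5$ and degree $r$ such that $h^0(E\ts a)>0$ for all $a\in J$. Then $E\simeq R_H$ for some line bundle $H$ with class in $\Sigma_r(C)$.
\end{proposition}
\begin{proof}
Let $\cA=p_*(E\ts\cP)$. This sheaf has positive rank. Assume first that
\begin{equation}\label{eq:bound}
\deg\cA\ge-r.
\end{equation}

1. We claim that $\cA$ contains a line bundle of degree at least $-r$. If $\rk\cA\ge2$, choose a point $x\in C$ and a linear form on the fibre $E_x$ such that the induced map $\cA\to\cP_x$ is nonzero. Its image is a subsheaf of $\cP_x$, so it has degree at most $0$. Its kernel is $p_*(E_1\ts\cP)$, where $E_1\subset E$ is the corresponding subsheaf of colength one. This kernel has rank $\rk\cA-1$ and degree at least $\deg\cA$. Repeating the construction, we arrive at a subsheaf $p_*(E_k\ts\cP)\subset\cA$ of rank one. It is the kernel of a map between vector bundles on a smooth surface, hence a line bundle. We write it as $H^{-1}$. Then $e=H\cdot\Th\le r$.

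2. The inclusion $H^{-1}\subset\cA$ is a nonzero section of $E\ts H\ts\cP$ on $C\times J$, that is, a nonzero section of $E\ts p_{C*}(H\ts\cP)$ on $C$. In particular, $H\ts\cP_x$ is effective for all $x\in C$. If $H$ were not ample, all these line bundles would be trivial on the nonzero abelian subvariety $K(H)^0\subset J$. This is impossible, as $C$ generates $A$. So $H$ is ample, and we obtain a nonzero map $R_H\to E$.

3. Let $h=\frac12H^2$. Both $R_H$ and $E$ are stable, so $e\le h$. The Hodge index theorem gives $4h\le e^2$. Since $e\le5$, the pair $(e,h)$ is one of $(4,4)$, $(5,5)$, $(5,6)$. In the last case $H-2\Th$ has square $0$ and degree $1$, so it is the class of an elliptic curve $\Gamma\subset J$ with $\Gamma\cdot\Th=1$. Then the genus two curve $\Th$ maps with degree one onto $J/\Gamma$, which is absurd. Therefore $e=h$, and the map $R_H\to E$ between stable bundles of slope one is an isomorphism.

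4. It remains to prove \eqref{eq:bound}. The bundle $E'=E^*\ts K$ also satisfies the assumptions of the proposition. Let $\cA'=p_*(E'\ts\cP)$ and $\cB=R^1p_*(E\ts\cP)$. By \eqref{eq:grr} we have $\deg\cB-\deg\cA=2r$. Relative duality gives $\cB^*\simeq(-1)^*\cA'$. The torsion of $\cB$ has nonnegative degree, so $\deg\cB\ge-\deg\cA'$ and
\[\deg\cA+\deg\cA'\ge-2r.\]
If \eqref{eq:bound} fails, then $\deg\cA'>-r$. Steps 1--3 show that $E'\simeq R_H$ with $H\in\Sigma_r(C)$. But then $\deg\cA'=-r$ by Lemma \ref{lm:h0}, a contradiction.
\end{proof}

\begin{remark}\label{rk:dual}
For $r\le4$ we recover the results of Raynaud and Pauly quoted in the introduction. Note also that if $R$ is a rank $4$ Raynaud bundle, then so is $R^*\ts K$.
\end{remark}

Choose a rank $4$ Raynaud bundle $R$ and let $L$ be the line bundle of degree one with $\det R\ts L=\kappa^5$. Define
\begin{equation}\label{eq:f}
f:J\to\cM_5,\qquad a\mapsto(R\ts a)\oplus(L\ts a^{-4}),
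\end{equation}
and let $Z=f(J)$ with the reduced structure. By Lemma \ref{lm:stable} the fibres of $f$ are the cosets of $K(2\Th)=J[2]$. We will see in Section \ref{sec:local} that $f$ is unramified. Hence $Z\simeq J/J[2]$, and $f:J\to Z$ is an \'etale cover of degree $16$.

\begin{theorem}\label{th:base}
The locus $B_5$ is the disjoint union of $Z$ and of the $25\nu_5(C)$ stable bundles of the form $R_H$ in $\cM_5$. The latter are reduced points of the base scheme.
\end{theorem}
\begin{proof}
The stable base points are described by Propositions \ref{pr:stable base} and \ref{pr:reduced} and Corollary \ref{cr:count}. A polystable bundle is a base point if and only if one of its stable summands is. If it is not stable, this summand has rank at most $4$. By Proposition \ref{pr:stable base} and Remark \ref{rk:sigma} it is of the form $R\ts a$. The remaining summand is a line bundle, which is fixed by the determinant.
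\end{proof}

\section{Normal cone}
\subsection{Local model}\label{sec:local}
Let $z\in Z$. After changing the choice of $R$ we can assume that $z=R\oplus L$. We have
\[V=H^1(\End_0(R\oplus L))=T\oplus N_0\oplus N_+\oplus N_-,\]
where
\[T=H^1(\cO_C),\quad N_0=H^1(\End_0R),\quad N_+=H^1(R\ts L^{-1}),\quad N_-=H^1(R^*\ts L).\]
These spaces have dimensions $2,15,4,4$, and we denote their elements by $t,\xi,e_+,e_-$. The group $G=\bC^*$ of automorphisms of $R\oplus L$ modulo scalars acts on them with weights $0,0,1,-1$.

By the slice theorem (see \cite{laszlo}), the completion of $V$ at the origin is the base of an equivariant versal deformation of $R\oplus L$ with fixed determinant, and
\[\widehat\cO_{\cM_5,z}=\bC[[V^*]]^G.\]
The fixed locus of $G$ parametrizes direct sums. We choose coordinates so that the family over $T\oplus N_0$ is $(R_\xi\ts a_t)\oplus(L\ts a_t^{-4})$. Here $a_t$ is the universal deformation of $\cO_C$, and $R_\xi$ is the universal deformation of $R$ with fixed determinant. Thus $\cM_5$ is formally isomorphic at $z$ to
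\begin{equation}\label{eq:model}
T\times N_0\times Q,\qquad Q=\{e_+\ts e_-\}\subset N_+\ts N_-,
\end{equation}
and $f$ is the inclusion of $T$. In particular, $f$ is unramified, and the fibre at $z$ of the normal cone of $Z$ is $N_0\times Q$.

\subsection{Leading term}
Let $I$ be the ideal of $Z$ and let $\mathfrak m$ be the ideal of $z$. The section $\vt$ vanishes on $Z$. After trivializing $\cL$ near $z$ we can write
\[\vt\equiv\alpha(\xi)+\beta(e_+\ts e_-)\pmod{\mathfrak mI},\]
where $\alpha$ and $\beta$ are linear maps from $N_0$ and $N_+\ts N_-$ to $H^0(J,\cO(5\Th))$. In order to control $\beta$ we use an argument with evaluation maps similar to \cite[\S2.1]{pauly}.

\begin{lemma}\label{lm:span}
Let $F$ be the tensor product of a rank $4$ Raynaud bundle and a line bundle of degree one. Then the lines $H^0(F(-x))$, for $x\in C$, span $H^0(F)$.
\end{lemma}
\begin{proof}
The bundle $F$ is stable of slope $2$. Hence $\Hom(F,K)=0$ and $h^0(F)=4$. By Lemma \ref{lm:h0} all the spaces $H^0(F(-x))$ are lines. Let $U$ be their span and let $u=\dim U$. We have $u\ge2$, as a nonzero section cannot vanish everywhere. The evaluation map $U\ts\cO_C\to F$ has constant rank $u-1$. Its kernel is a line bundle $\Lambda^{-1}$, and its image has degree $\deg\Lambda$. The fibres of $\Lambda^{-1}$ span $U$, so $h^0(\Lambda)\ge u$. If $u=2$ then $\deg\Lambda\ge2$, and if $u=3$ then $\deg\Lambda\ge4$. In both cases the image has slope at least $2$, contradicting the stability of $F$.
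\end{proof}

\begin{proposition}\label{pr:leading}
If $\alpha(\xi)+\beta(e_+\ts e_-)=0$, then $\xi=0$ and $e_+\ts e_-=0$.
\end{proposition}
\begin{proof}
Let $x\in C$ and $b=L^{-1}(x)\in J$. The four spaces $H^i(R\ts b)$ and $H^i(L\ts b)$, for $i=0,1$, have dimension one. By Section \ref{sec:theta}, the function $\vt(-,b)$ on the versal deformation is a unit times the determinant of a $2\times2$ matrix vanishing at the origin. The linear parts of its diagonal entries depend only on $t$ and $\xi$. The linear parts of the other two entries are the cup products
\[u_x(e_+):H^0(L\ts b)\to H^1(R\ts b),\qquad v_x(e_-):H^0(R\ts b)\to H^1(L\ts b).\]
It follows that $\alpha(\xi)$ vanishes at $b$, and that the value of $\beta(e_+\ts e_-)$ at $b$ is a nonzero multiple of $u_x(e_+)v_x(e_-)$. Our assumption implies
\begin{equation}\label{eq:uv}
u_x(e_+)\,v_x(e_-)=0\qquad\text{for all }x\in C.
\end{equation}

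By Serre duality, $e_\pm$ is a linear form on $H^0(F_\pm)$, where
\[F_+=R^*\ts K\ts L,\qquad F_-=R\ts K\ts L^{-1}.\]
Lemma \ref{lm:span} applies to both bundles (see Remark \ref{rk:dual}). As $L\ts b=\cO_C(x)$, the element $u_x(e_+)$ is the restriction of $e_+$ to the line $H^0(F_+(-x))$. Let $\bar x$ be the point with $\cO_C(x+\bar x)=K$. The element $v_x(e_-)$ is the restriction of $e_-$ to the image of
\[H^0(R\ts L^{-1}(x))\ts H^0(K(-x))\to H^0(F_-),\]
which is the line $H^0(F_-(-\bar x))$. If $e_+$ and $e_-$ were both nonzero, Lemma \ref{lm:span} would imply that both factors in \eqref{eq:uv} are nonzero for general $x$. Therefore $e_+\ts e_-=0$, and so $\alpha(\xi)=0$.

Finally, $\vt(R_\xi\oplus L)=\vt(R_\xi)\vt(L)$ and $\vt(L)\ne0$. Hence $\xi$ is in the kernel of the derivative of $\vt$ at $R$. By Proposition \ref{pr:reduced} we get $\xi=0$.
\end{proof}

\begin{corollary}\label{cr:resolve}
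Let $\pi:\widetilde\cM_5\to\cM_5$ be the blow-up of $B_5$ with its reduced structure and let $D$ be the exceptional divisor. Then $\theta_5\circ\pi$ is a morphism, and it pulls $\cO(1)$ back to $\pi^*\cL(-D)$.
\end{corollary}
\begin{proof}
The components of $\vt$ define sections of $\pi^*\cL(-D)$ without common zeros outside of $D$. They have no common zeros over $Z$ by Proposition \ref{pr:leading}, and none over the isolated points by Proposition \ref{pr:reduced}.
\end{proof}

\subsection{The Segre class}
The map $f$ is induced by the family $(R\ts\cP)\oplus(L\ts\cP^{-4})$. The spaces $N_0,N_+,N_-$ are the fibres of the following bundles on $J$:
\[\cN_0=N_0\ts\cO_J,\qquad \cN_+=R^1p_*(R\ts L^{-1}\ts\cP^5),\qquad \cN_-=R^1p_*(R^*\ts L\ts\cP^{-5}).\]
The corresponding sheaves $p_*$ vanish by stability. So \eqref{eq:grr} gives $\ch\cN_\pm=4+100\Th$, and
\begin{equation}\label{eq:sN}
s(\cN_\pm)=e^{-100\Th}=1-100\Th+5000\Th^2.
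\end{equation}
Applying \eqref{eq:grr} to the two summands of the family, we also obtain
\begin{equation}\label{eq:L}
c_1(f^*\cL)=4\Th+16\Th=20\Th.
\end{equation}

\begin{lemma}\label{lm:segre}
We have $f^*s(Z,\cM_5)=20-7000\,\Th+1260000\,\Th^2$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the pull-back to $J$ of the normal cone of $Z$, and let $\mathcal Q\subset\cN_+\ts\cN_-$ be the cone of tensors of rank at most one. We first compare these two cones.

The direct sums \eqref{eq:f} form a smooth substack of the smooth moduli stack of bundles with determinant $\kappa^5$. In the versal deformation it is the subspace $T\subset V$. The pull-back of its normal bundle to $J$ is the cokernel of the Kodaira-Spencer map, which equals $\cN_0\oplus\cN_+\oplus\cN_-$. Let $I'\subset I$ be the ideal of functions on $\cM_5$ vanishing to second order along this substack. In the coordinates \eqref{eq:model} it is generated by $I^2$ and by the linear forms on $N_+\ts N_-$. Taking the linear term, respectively the mixed part of the quadratic term, we get isomorphisms
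\[f^*(I/I')\simeq\cN_0^*,\qquad f^*(I'/I^2)\simeq(\cN_+\ts\cN_-)^*.\]
Together with the local product decomposition \eqref{eq:model}, they give an exact sequence of cones
\[0\to\cN_0\to\mathcal C\to\mathcal Q\to0\]
in the sense of \cite[Example 4.1.6]{fulton}. Consequently $s(\mathcal Q)=c(\cN_0)\cap s(\mathcal C)=s(\mathcal C)$.

We have $\bP(\mathcal Q)=\bP(\cN_+)\times_J\bP(\cN_-)$, and its hyperplane class is the sum $h_++h_-$ of the hyperplane classes of the factors. The direct image of $h_+^{3+i}h_-^{3+j}$ on $J$ is $s_i(\cN_+)s_j(\cN_-)$. Summing the direct images of all powers of $h_++h_-$, we find
\[s(\mathcal Q)=\sum_{i,j\ge0}\binom{6+i+j}{3+i}s_i(\cN_+)s_j(\cN_-).\]
By \eqref{eq:sN} this equals $20-2\cdot35\cdot100\,\Th+(2\cdot56\cdot5000+70\cdot10000)\,\Th^2$.
\end{proof}

\section{Degree formula}
\subsection{Rank five}

\begin{theorem}\label{th:degree}
For any curve $C$ of genus two, we have $\deg\theta_5=9224-25\,\nu_5(C)$.
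\end{theorem}
\begin{proof}
By Corollary \ref{cr:resolve} the degree equals $(\pi^*\cL-D)^{24}$, and we compute it using \eqref{eq:segre}. We have $\cL^{24}=22724$ by Corollary \ref{cr:volume} of the appendix. The $25\nu_5(C)$ isolated points of $B_5$ are smooth points of $\cM_5$, so each of them contributes $1$. By \eqref{eq:L} and Lemma \ref{lm:segre}, the contribution of $Z$ is
\begin{multline*}
\frac1{16}\int_J(1+20\Th)^{24}\,(20-7000\,\Th+1260000\,\Th^2)\\
=\frac2{16}\left(\binom{24}2\cdot20^3-24\cdot20\cdot7000+1260000\right)=\frac{108000}8=13500.
\end{multline*}
Therefore $\deg\theta_5=22724-13500-25\nu_5(C)$.
\end{proof}

\begin{remark}
If the symmetric endomorphisms of $J$ form the ring $\mathbb Z[\frac{1+\sqrt5}2]$, then $\nu_5(C)=2$ and $\deg\theta_5=9174$. An example is the curve $y^2=x^5-1$. In rank $4$ the same computation involves only isolated points and gives the value $46-16=30$ of \cite{pauly}.
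\end{remark}

\subsection{Higher rank}
The degree of $\theta_r$ is constant on a dense open subset of the moduli space of curves. We denote this value by $d_r$.

\begin{theorem}\label{th:drop}
For any $r\ge5$ and any curve $C$, we have $\deg\theta_r\le d_r-r^2\nu_r(C)$. There exist curves with $\nu_r(C)>0$.
\end{theorem}
\begin{proof}
No class in $\Sigma_r(C)$ is proportional to $\Th$. Hence each of them remains algebraic only on a proper analytic subset of the deformation space of $C$. We choose a deformation $C_t$ of $C=C_0$ over a disc which is not contained in any of these subsets, and such that the theta map of $C_t$ has degree $d_r$ for $t\ne0$. We identify all the spaces $H^0(J_t,\cO(r\Th))$ with one vector space $S$.

At every point $R$ of Corollary \ref{cr:count} the image of the derivative of $\vt$ is a hyperplane in $S$, by Proposition \ref{pr:reduced}. Let $\ell\subset S$ be a general line. It is not contained in these hyperplanes. Moreover, the fibre of $\theta_r$ over $\ell$ consists of $\deg\theta_r$ stable bundles at which $\theta_r$ is \'etale. These bundles deform to \'etale points of the fibre over $\ell$ for small $t$.

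The map $\vt$ followed by the projection $S\to S/\ell$ is a local isomorphism at $R$. By the implicit function theorem there is a deformation $E_t$ of $R$ with $\vt(E_t)\in\ell$. Assume that $\vt(E_t)=0$ for all $t$. By Lemma \ref{lm:h0} and semicontinuity, $h^0(E_t\ts a)=1$ for all small $t$ and all $a\in J_t$. These spaces form a line bundle on the relative Jacobian, whose restriction to $J$ has class $-H$ with $H\in\Sigma_r(C)$. This contradicts the choice of the disc. So $\vt(E_t)\ne0$ for small $t\ne0$, and $E_t$ is one more \'etale point of the fibre over $\ell$. The number of \'etale points in a fibre is at most the degree. Hence $d_r\ge\deg\theta_r+r^2\nu_r(C)$.

The order $\mathbb Z[x]/(x^2-rx+r)$ has positive non-square discriminant $r(r-4)$. A very general point of the Humbert surface of this discriminant is a simple principally polarized abelian surface on which this order acts by symmetric endomorphisms \cite[Ch.~IX]{geer}. Being simple, it is the Jacobian of a smooth curve $C$, and $\nu_r(C)>0$ by Remark \ref{rk:sigma}.
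\end{proof}

\section{Appendix. Volume formula}
The top self-intersection of $\cL$ is given by the leading coefficient of the Verlinde polynomial. We recall the known formulas in the normalization that we need. Define
\[\zeta_r=\sum_{m_1,\dots,m_{r-1}\ge1}\ \prod_{1\le i\le j<r}\frac1{(m_i+\dots+m_j)^2}.\]

\begin{theorem}[{\cite{witten}, see also \cite[\S3]{bbv}}]
For any curve of genus two and any $r\ge2$, we have
\[\frac{\cL^{r^2-1}}{(r^2-1)!}=\lim_{k\to\infty}\frac{h^0(\cM_r,\cL^k)}{k^{r^2-1}}=\frac{r^2\,\zeta_r}{(2\pi)^{r(r-1)}}.\]
\end{theorem}

The first values of $\zeta_r$ are (see \cite{bbv} and \cite{zhao})
\[\zeta_2=\frac{\pi^2}6,\qquad \zeta_3=\frac{\pi^6}{2835},\qquad \zeta_4=\frac{23\,\pi^{12}}{2554051500},\qquad \zeta_5=\frac{\pi^{20}}{650970015609375}.\]
For $r=2,3,4$ we obtain $\cL^{r^2-1}=1,2,46$, in agreement with \cite{nr,ortega,pauly}.

\begin{corollary}\label{cr:volume}
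On $\cM_5$ we have $\cL^{24}=22724$.
\end{corollary}
\begin{proof}
We have
\begin{align*}
24!&=2^{22}\cdot3^{10}\cdot5^4\cdot7^3\cdot11^2\cdot13\cdot17\cdot19\cdot23,\\
650970015609375&=3^{10}\cdot5^6\cdot7^3\cdot11^2\cdot17.
\end{align*}
Therefore $\cL^{24}=24!\cdot25\cdot\zeta_5/(2\pi)^{20}=4\cdot13\cdot19\cdot23=22724$.
\end{proof}

\end{document}
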